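\documentclass[11pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\x{\hfill$\square$\bigskip}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\n{\mathfrak{n}}
\def\ad{\mathop{\rm ad}\nolimits}
\def\Ad{\mathop{\rm Ad}\nolimits}

\begin{document}

\title{Algebraic Graphs That Cannot Attain the Even Cycle Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study graphs on $O(q^k)$ vertices which are defined over $\F_q$ by equations of bounded complexity. For $k=2,3,5$ the generalized polygons give such graphs with about $q^{k+1}$ edges and no cycle of length at most $2k$. We prove that in large characteristic this happens for no other $k\geq2$. For $k=4$ we show that the graph must contain a cycle of length exactly $8$. If the equations are required to work modulo every large prime, no assumption on the number of vertices is needed.
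\end{abstract}

\section{Introduction}

Let $V\subseteq \A^M\times\A^M\times\A^M$ be an algebraic set over a field $K$. The \emph{algebraic graph} $G(V,K)$ has as edges the pairs $\{u,v\}$ with $u\neq v$ such that
\[
(u,v,w)\in V(K)\quad\textrm{for some } w,
\]
and as vertices the ends of these edges. It has \emph{complexity at most $M$} if $V$ is defined by at most $M$ equations of degree at most $M$. The variables $w$ let one impose inequations, or conditions such as being a square.

Bondy and Simonovits \cite{BS} proved that a graph on $m$ vertices with no cycle of length $2k$ has $O_k(m^{1+1/k})$ edges. The girth conjecture, attributed to Erd\H{o}s \cite{Er}, says that this order is attained by graphs with no cycle of length at most $2k$.

For $k\geq 2$ the conjecture is known only when $k=2,3,5$, where one uses generalized polygons \cite{Be}. These give algebraic graphs of bounded complexity over every $\F_q$, with about $q^k$ vertices and $q^{k+1}$ edges. The graphs of Wenger \cite{We}, Lazebnik--Ustimenko--Woldar \cite{LUW} and Terlep--Williford \cite{TW} are also algebraic, with degree about $q$. Much effort has gone into finding equations of this kind for another value of $k$, above all for $k=4$; see the surveys \cite{LSW,Ve}. This is the problem that we consider.

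\bigskip

{\bf Question:} For which $k$ are there algebraic graphs of bounded complexity, over arbitrarily large fields $\F_q$, with $O(q^k)$ vertices, at least a constant times $q^{k+1}$ edges, and no cycle of length at most $2k$?

\bigskip

We prove that, when the characteristic is large in terms of the complexity, the only values $k\geq2$ are $2$, $3$ and $5$ (Theorem \ref{girth}). In particular this settles the question over prime fields. For $k=4$ it is enough to forbid the cycle of length $8$ (Theorem \ref{eight}). We do not decide the girth conjecture itself, and we say nothing about fixed small characteristic.

The closest earlier result that we know is the theorem of Feit and Higman \cite{FH}. It gives the same three values for regular bipartite graphs which meet the Moore bound exactly, but it does not allow the loss of a constant factor. Obstructions to algebraic constructions avoiding complete bipartite graphs were studied in \cite{BBK,BJ}. In the other direction, Verstra\"ete and Williford \cite{VW} found algebraic graphs with $q^4$ vertices and about $q^5$ edges in which no two vertices are joined by three internally disjoint paths of length $4$. Conlon \cite{Co} obtained a bounded number of paths for every $k$. So the difficulty is to prove that a second path exists, and that it is rational.

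Rational cycles will come from the Lang--Weil bound \cite{LW}, once we have an absolutely irreducible family of cycles. We will use the following standard lemma. The same argument is applied to reduced components of a hypersurface section by Aubry, McGuire and Rodier \cite[Lemma 2.1]{AMR}.

\begin{lemma}\label{smooth}
If an algebraic set over a perfect field $K$ has a smooth $K$-rational point, then its absolutely irreducible component through that point is defined over $K$.
\end{lemma}

Proof:
All the conjugates of the component contain the point, and a smooth point lies on only one component.
\x

In characteristic $0$, an extension $K'/K$ is \emph{regular} if $K$ is algebraically closed in $K'$. Examples are $K((t))$ and the function field of an absolutely irreducible variety. A tower of regular extensions is regular.

In Section 2 we construct short relations in nilpotent groups, over a regular extension of the ground field. In Section 3 we approximate an algebraic graph near an edge by such a group, and lift the relation to a cycle. Section 4 treats graphs whose degree is any power of $q$.

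\section{Relations in Nilpotent Groups}

In this section $K$ has characteristic $0$, and $\n$ is a Lie algebra of finite dimension $n$ over $K$, generated by two nonzero elements $X,Y$. We assume that $\n$ is graded by $\mathbb{Z}^2$, with $X$ and $Y$ of degrees $(1,0)$ and $(0,1)$. Then $\n$ is nilpotent. Let $N$ be the corresponding unipotent group. Linear spans are taken over a large algebraically closed field $\Omega\supseteq K$.

Let $A=\{a(s)\}$ and $B=\{b(s)\}$ be two copies of the additive group of $\Omega$. Map the free product $A*B$ to $N$ by $a(s)\mapsto\exp(sX)$ and $b(s)\mapsto\exp(sY)$. A \emph{relation} of length $l$ is a word of $l$ letters, taken alternately from $A$ and $B$, which is nontrivial in $A*B$ and trivial in $N$. Some of its parameters may be $0$. The relation is \emph{smooth} if the map $\A^l\to N$ which evaluates such words has surjective differential there. Our aim is a smooth relation of length $2n-2$.

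\subsection{Using the Tree}

The group $A*B$ acts on the tree whose vertices are the cosets $gA$ and $gB$, with an edge $g$ joining $gA$ to $gB$. Two edges at a vertex have the form $g$ and $ga(s)$, or $g$ and $gb(s)$. We call $s$ the \emph{step} at that vertex. Up to the action of the group, a path is determined by the type of its first vertex and by its steps. The path is \emph{generic} if its steps are algebraically independent over $K$. Subpaths and reversals of generic paths are generic.

Put $V_v=\Ad(g)X$ if $v=gA$, and $V_v=\Ad(g)Y$ if $v=gB$. On a path $(v_i)$ we write $V_i$ for $V_{v_i}$. If a neighbour $u$ of $v$ is moved around $v$, the derivative of $V_u$ is $[V_v,V_u]$. Let $S(v)$ be the span of $V_v$ and of the $V_u$ for all neighbours $u$ of $v$. It contains these derivatives.

We will often use three simple facts. An inclusion between spans which holds for one generic path holds for all generic paths of the same length and type. A subspace which does not depend on a step, and contains some vector for the generic value of that step, contains the corresponding vector for every value. Finally, a subspace does not depend on a step if it contains the derivatives of a spanning set with respect to that step.

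\begin{lemma}\label{growth}
On a generic path with $l\leq n$ vertices, the vectors $V_1,\ldots,V_l$ are linearly independent.
\end{lemma}

Proof:
Let $N_l$ be the closure in $N$ of the set of values of the alternating words of length $l$ with a given type of first letter. It is irreducible, and $N_l\subseteq N_{l+1}$. If equality holds then $N_l$ is stable under right multiplication by $A$ and $B$, so it equals $N$. Hence $\dim N_l=l$ for $l\leq n$. The columns of the differential of the evaluation map are the $V_i$, after right translation to the identity. In characteristic $0$ its generic rank is $\dim N_l$.
\x

A \emph{fork} with $n$ vertices is a path $v_1,\ldots,v_{n-1}$ together with a further neighbour $v_n$ of $v_{n-2}$. Paths and forks with $n$ vertices both have $n-2$ steps, and
\[
J=\det(V_1,\ldots,V_n)
\]
is a polynomial in the steps, because $\Ad(g)$ has determinant $1$. We call a path or fork \emph{critical} if its $n$ vertices are distinct, $J=0$ and $dJ\neq0$. The next proof is a formal version of bifurcation from a simple eigenvalue \cite{CR}.

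\begin{lemma}\label{bif}
If there is a critical path or fork with steps in a field $K'\supseteq K$, then there is a smooth relation of length $2n-2$ over $K'((\epsilon))$.
\end{lemma}

Proof:
Let $e_i$ be $a$ or $b$, according to the type of $v_i$. Put $\rho_i(\tau)=ge_i(\tau)g^{-1}$, where $g$ is any edge at $v_i$, and
\[
W(s,\tau)=\rho_1(\tau_1)\cdots\rho_n(\tau_n).
\]
For a path with first edge $1$ and steps $s_2,\ldots,s_{n-1}$, this is
\[
e_1(\tau_1)\,e_2(\tau_2+s_2)\cdots e_{n-1}(\tau_{n-1}+s_{n-1})\,e_n(\tau_n)\,e_{n-1}(-s_{n-1})\cdots e_2(-s_2).
\]
For a fork with step $s'$ towards $v_n$, take the word of the path $v_1,\ldots,v_{n-1}$ and replace its letter $e_{n-2}(-s_{n-2})$ by $e_{n-2}(s'-s_{n-2})\,e_n(\tau_n)\,e_{n-2}(-s')$. In both cases $W$ has $2n-2$ letters.

In $N$ we have $\log W(s,\epsilon\theta)=\epsilon\Psi(s,\theta,\epsilon)$, where $\Psi$ is polynomial and
\[
\Psi(s,\theta,0)=\sum_i\theta_iV_i(s).
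\]
At the critical point $s^0$ the matrix $(V_i)$ has rank $n-1$, since $dJ\neq0$. Let $\theta^0$ span its kernel, and let $\xi\neq0$ be a linear form vanishing on its image. Then $dJ$ is a multiple of $\xi(\sum\theta_i^0\,dV_i)$, so the latter is nonzero. Therefore $\Psi(\cdot,\cdot,0)$ has surjective differential at its zero $(s^0,\theta^0)$. By Hensel's lemma this zero lifts to a zero $(s,\theta)$ of $\Psi$ over $K'[[\epsilon]]$, where the differential is still surjective.

It remains to see that $W(s,\tau)\neq1$ in $A*B$, where $\tau=\epsilon\theta\neq0$. Delete leaves $v_i$ with $\tau_i=0$ as long as possible. Up to conjugation, $W$ becomes the word of the remaining tree. If that tree is one vertex, the word is one nonzero letter. Otherwise each leaf contributes a letter with parameter $\tau_i\neq0$. Every other parameter is congruent modulo $\epsilon$ to the step between two distinct edges of the critical tree, so it is nonzero too. The word is then cyclically reduced and nonempty.
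\x

\subsection{First Case}

Put $Z=[X,Y]$. In this subsection we suppose that $[X,Z]\neq0$ and $[Y,Z]\neq0$. Then $\dim S(v)\geq4$ for every vertex $v$.

\begin{lemma}\label{stars}
Let $v_1,\ldots,v_l$ be a generic path with $l\geq2$, and let $E=\langle V_1,\ldots,V_l\rangle+S(v_l)$. If $S(v_1)\subseteq E$, then $S(v_i)\subseteq E$ for $i\leq\min(3,l)$.
\end{lemma}

Proof:
We may assume $l\geq3$. Move $v_1$ around $v_2$, keeping the other vertices fixed. The derivative of $V_1$ lies in $S(v_1)$, so $E$ does not move. Hence $E$ contains $S(u)$ for every neighbour $u$ of $v_2$. It follows that $E$ contains $S(v_2)$ and $S(v_3)$.
\x

The linear forms in the next proof are a discrete analogue of the abnormal extremals of a distribution of rank two. For the related question of their corank, see \cite{DZ}.

\begin{lemma}\label{first}
In the first case there is a critical path over a regular extension of $K$.
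\end{lemma}

Proof:
Consider paths $v_0,\ldots,v_{n-1}$ with $v_0=B$ and $v_1=A$, with steps $s_1,\ldots,s_{n-2}$, together with linear forms $\xi$ on $\n$ such that
\begin{equation}\label{conormal}
\xi(V_0)=\xi(V_1)=\cdots=\xi(V_{n-1})=0.
\end{equation}
Put $h_i=\xi([V_i,V_{i+1}])$. The first two equations do not involve the steps. The Jacobian matrix of the others with respect to the steps is triangular, with diagonal $h_1,\ldots,h_{n-2}$.

We exhibit a rational solution. Let $\xi_\pm$ vanish on $X$, $Y$ and all brackets of length at least $4$, and let
\[
\xi_\pm(Z)=\pm1,\qquad \xi_\pm([X,Z])=2,\qquad \xi_\pm([Y,Z])=-2.
\]
Then $\xi_-\circ\exp(\ad X)=\xi_+$ and $\xi_+\circ\exp(\ad Y)=\xi_-$. So $\xi=\xi_-$, with all steps equal to $1$, solves (\ref{conormal}), and every $h_i$ is $\pm1$. At this point any four consecutive $V_i$ are independent, since they are conjugate to $X$, $Y$, $\exp(\pm\ad X)Y$ and $\exp(\mp\ad Y)X$.

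By Lemma \ref{smooth}, this point lies on an absolutely irreducible component defined over $K$, of dimension $n-2$. Let $K'$ be its function field, and from now on let $(\xi,s)$ be its generic point. The steps and the $h_i$ are nonzero. Choose a shortest run of consecutive $V_i$ which is linearly dependent, and renumber it $V_0,\ldots,V_j$. Then $4\leq j\leq n-1$.

We claim that $v_0,\ldots,v_{j-1}$ and $v_1,\ldots,v_j$ are generic. Let $g$ be an edge of one of them, and let $\xi'=\xi\circ\Ad(g)$. The triangular argument, applied in both directions from $g$, shows that all the steps are algebraic over $K(\xi')$. So $K(\xi')$ has transcendence degree $n-2$. But $\xi'$ lies in a vector space of dimension $n-j$, defined over the field generated by the $j-2$ steps of the subpath. These steps must therefore be algebraically independent.

Let $T=\langle V_1,\ldots,V_{j-1}\rangle$. By minimality $V_0\in T+S(v_{j-1})$. As $v_0$ is a generic neighbour of $v_1$, we get $S(v_1)\subseteq T+S(v_{j-1})$. The same argument applies at the other end, so
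\begin{equation}\label{link}
T+S(v_1)=T+S(v_{j-1}).
\end{equation}

Discard the vertices outside the run, and extend it to a path $v_0,\ldots,v_{n-1}$ using new indeterminates over $K'$ as steps. We show that this path is critical. Its vertices are distinct and $J=0$. The path $v_1,\ldots,v_{n-1}$ is generic, so $H=\langle V_1,\ldots,V_{n-1}\rangle$ is a hyperplane. Moving $v_0$ around $v_1$, we see that $dJ\neq0$ provided that $w=[V_1,V_0]$ is not in $H$. The form $\xi$ shows that $w\notin\langle V_1,\ldots,V_j\rangle$.

Suppose that $w\in H$, and take $i$ minimal with $w\in\langle V_1,\ldots,V_{i+1}\rangle$. Then $j\leq i\leq n-2$. This span equals $\langle V_1,\ldots,V_i,w\rangle$, which does not depend on the step at $v_i$, so it contains $S(v_i)$. Take $r$ maximal with
\[
S(v_i)\subseteq E=\langle V_r,\ldots,V_{i+1}\rangle .
\]
We have $1\leq r\leq i-2$, because $\dim S(v_i)\geq4$. By maximality, $E=\langle V_{r+1},\ldots,V_i\rangle+S(v_i)$. This does not depend on the position of $v_r$, so it contains $S(v_{r+1})$. By Lemma \ref{stars} it also contains $S(v_{r+2})$. These are statements about a generic path, so we may lower all the indices by an even number until $r\in\{1,2\}$. We conclude that $S(v_3)\subseteq H$.

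Since $j+1\leq n-1$, we may apply (\ref{link}) to the path $v_3,\ldots,v_{j+1}$. With $T'=\langle V_3,\ldots,V_{j+1}\rangle$, this gives
\[
S(v_{j+1})\subseteq T'+S(v_3)\subseteq H.
\]
Lemma \ref{stars} for the reversed path gives $S(v_{j-1})\subseteq H$, and then (\ref{link}) gives $S(v_1)\subseteq H$. So attaching a generic neighbour to $v_1$ does not enlarge $H$. This contradicts Lemma \ref{growth}.
\x

\subsection{Second Case}

Put $Y_j=(\ad X)^jY$. In this subsection we suppose that $[Y,Y_1]=0$, that $Y_4\neq0$, and that the $Y_j$ do not all commute. Applying $\ad X$ to the first condition gives $[Y,Y_2]=0$. Let $I$ be the ideal generated by $Y$. Its dimension is $d=n-1\geq6$.

We call the vertices $gB$ \emph{points} and the vertices $gA$ \emph{lines}. For a point $u=gB$, the vectors
\[
U=\Ad(g)Y,\qquad U'=\Ad(g)Y_1,\qquad U''=\Ad(g)Y_2
\]
do not depend on the choice of $g$. When $u$ moves along a line, $U'$ and $U''$ are the first two derivatives of $U$. For a line $\ell=gA$, let $R(\ell)=\Ad(g)\langle Y_0,Y_1,\ldots\rangle$. This is the span of the vectors $U$ of its points, and it has dimension at least $5$.

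If $\ell$ and $\ell'$ meet at $u$ with step $y$, then $V_{\ell'}=V_\ell-yU'$. So, for a generic path $\ell_0,u_1,\ell_1,u_2,\ldots$, Lemma \ref{growth} says that
\begin{equation}\label{indep}
\textrm{the first $d$ terms of } U_1,U_1',U_2,U_2',\ldots\textrm{ are independent.}
\end{equation}
Write $R_i=R(\ell_i)$, $\Pi_i=\langle U_i,U_i'\rangle$ and $T_i=\Pi_1+\cdots+\Pi_i$.

\begin{lemma}\label{line}
If $m\geq2$ and $2m\leq d-2$, then $R_{m-1}\not\subseteq T_m$.
\end{lemma}

Proof:
Take a counterexample with $m$ minimal. Then $m\geq3$, since $\dim R_1\geq5$. Reversing the path gives $R_1\subseteq T_m$. Let $W=\Pi_2+\cdots+\Pi_m$. By minimality, applied to $u_2,\ldots,u_m$ in both directions, $W$ contains neither $R_{m-1}$ nor $R_2$. So $F=W+R_{m-1}$ has codimension at most $1$ in $T_m$.

If $U_2''\in F$, then $F$ does not move when $u_2$ moves along $\ell_2$, and so $R_2\subseteq F$. If $U_2''\notin F$, then $T_m=F+\langle U_2''\rangle$, because $U_2''\in R_1$. This space does not depend on $\ell_1$, so it contains $R(\ell)$ for every line $\ell$ through $u_2$. In either case $R_2\subseteq T_m$.

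Shifting the inclusion $R_1\subseteq T_m$ gives $R_2\subseteq W+\Pi_{m+1}$. By (\ref{indep}), this space meets $T_m$ in $W$. Hence $R_2\subseteq W$, a contradiction.
\x

\begin{lemma}\label{early}
Let $m=\lfloor d/2\rfloor$ and $H=T_{m-1}+\langle U_m\rangle$. Then neither $U_2''$ nor $[U_1,U_2]$ lies in $H$.
\end{lemma}

Proof:
Take $\ell_1=A$, and let $w$ be one of the two vectors. We have $w\notin T_2$. For $U_2''$ this follows from Hermite interpolation, as $Y_0,\ldots,Y_4$ are independent. The vector $[U_1,U_2]$ is nonzero because the $Y_j$ do not all commute, and it has degree $2$ in $Y$, whereas $T_2$ has degree $1$.

Add $U_3,U_3',U_4,\ldots,U_m$ to $T_2$ one at a time, and consider the first span which contains $w$. If it is $T_{i-1}+\langle U_i\rangle$, then it equals $T_{i-1}+\langle w\rangle$ and does not depend on $u_i$. It then contains $U_i'$, contrary to (\ref{indep}). If it is $T_i$, with $i\leq m-1$, then it equals $T_{i-1}+\langle w,U_i\rangle$ and contains $U_i'$. It then stays fixed when $u_i$ moves along $\ell_{i-1}$, so it contains $R_{i-1}$, contrary to Lemma \ref{line}.
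\x

\begin{lemma}\label{second}
In the second case there is a critical path or fork over a regular extension of $K$.
\end{lemma}

Proof:
Keep $m$ and $H$ as above. Fix a generic path $u_1,\ell_1,\ldots,u_m$ with $u_1=B$, $\ell_1=A$ and $u_2=a(x_0)B$, and let $K_1$ be the field generated over $K$ by its steps. Add the line $\ell_0=b(y)A$. The point $b(y)a(x)B$ of $\ell_0$ gives the vector
\[
f(x,y)=\exp(y\ad Y)\exp(x\ad X)Y \pmod H
\]
of $I/H$. If $\dim I/H=1$, we add one point $x$ of $\ell_0$ and obtain a path with $n$ vertices. If $\dim I/H=2$, we add two points $x,x'$ and obtain a fork with $n$ vertices. Up to a factor in $K_1^*$, the determinant $J$ is respectively
\[
y\,f(x,y)\qquad\textrm{or}\qquad y\,\det\big(f(x,y),f(x',y)\big).
\]

At $(x_0,0)$ the new point coincides with $u_2$. There $f=f_x=0$, while $f_{xx}=U_2''$ and $f_y=[U_1,U_2]$ are nonzero modulo $H$, by Lemma \ref{early}. Choose a linear form on $I/H$ over $K_1$ which vanishes on neither of them, and let $P$ be the resulting coordinate of $f$. The curve $P=0$ is smooth at $(x_0,0)$, and its branch there is
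\[
x=x_0+\delta,\qquad y=\varphi(\delta)=c\,\delta^2+\cdots,\qquad c\neq0.
\]
At this point over $K_1((\delta))$ we have $x\neq0$, $y\neq0$ and $P_x\neq0$. This finishes the proof for the path.

For the fork, write $f=(P,Q)$. Suppose first that $Q$ does not vanish on the branch. There is a series $\delta'=-\delta+\cdots$ over $K_1$ with $\varphi(\delta')=\varphi(\delta)$. With $x'=x_0+\delta'$, the determinant vanishes and its derivative in $x$ is $P_x(x,y)Q(x',y)\neq0$.

Suppose next that $Q$ vanishes on the branch, so that $f(x,y)=0$ and $f_x(x,y)\neq0$. Take a new indeterminate for $x'$. The determinant vanishes, and its derivative in $x$ is $\det(f_x(x,y),f(x',y))$. Since $y$ is transcendental over $K_1$, the vectors $f(x',y)$ and $f_x(x',y)$ are independent, by (\ref{indep}) for the path starting at the point $x'$. So this derivative is a nonzero polynomial in $x'$. In both situations the vertices of the fork are distinct.
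\x

We can now collect the cases.

\begin{theorem}\label{relation}
If $n=5$ or $n\geq7$, there is a smooth relation of length $2n-2$ over a regular extension of $K$.
\end{theorem}

Proof:
Lemmas \ref{bif}, \ref{first} and \ref{second} deal with the two cases above. After exchanging $X$ and $Y$ if necessary, we may therefore assume that $[Y,Y_1]=0$, and that either $Y_4=0$ or all the $Y_j$ commute.

Suppose that $Y_4=0$. Applying $\ad X$ to $[Y,Y_2]=0$ gives $z:=[Y,Y_3]=-[Y_1,Y_2]$. These two expressions give $[X,z]=[Y_1,Y_3]=-[Y_1,Y_3]$, and the second gives $[Y,z]=0$. So $z$ is central, and $\n$ is spanned by $X,Y_0,\ldots,Y_3,z$. If $z\neq0$ then $n=6$, which is excluded. Otherwise $Y$ commutes with every $Y_j$, and applying $\ad X$ shows that the $Y_j$ all commute.

So we may assume that they commute. Then $X,Y_0,\ldots,Y_{k-1}$ is a basis of $\n$, where $k=n-1\geq4$. Put $Y(x)=\exp(x\ad X)Y$. With $x_1=0$, the word
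\[
\prod_{i=1}^k a(x_i)b(y_i)a(-x_i)
\]
has $2k$ letters, and its value is $\exp(\sum y_iY(x_i))$. It is a relation when
\[
(x_i)=(0,1,0,1,2,3,\ldots,k-3),\qquad (y_i)=(1,1,-1,-1,0,\ldots,0),
\]
where both lists stop after four terms if $k=4$. The image of the differential contains $Y(0),\ldots,Y(k-3),Y'(0),Y'(1)$, which span $\langle Y_0,\ldots,Y_{k-1}\rangle$ by Hermite interpolation. Varying the last letter gives $X$ as well.
\x

\noindent
{\bf Remark}: The algebra of dimension $6$ met in this proof is the positive part of $G_2$. It corresponds to the generalized hexagon, and to $k=5$.

\section{Degree About $q$}

Fix $M$, and fix $k=4$ or $k\geq6$. Put $n=k+1$. In the next two lemmas we suppose that, for each $i$, there is a graph $G(V_i,\F_{q_i})$ of complexity at most $M$ and characteristic greater than $i$, with
\begin{equation}\label{hyp}
\textrm{at most $Mq_i^k$ vertices, more than $iq_i^k$ edges, and no $2k$-cycle.}
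\end{equation}
Let $K$ be a nonprincipal ultraproduct of the fields, and let $V$ be the algebraic set over $K$ given by the $V_i$. The characteristic of $K$ is $0$. Varieties over $K$ come from varieties of bounded complexity over the $\F_{q_i}$. Counting statements refer to almost all $i$, and we drop this index.

By Lang--Weil \cite{LW}, an absolutely irreducible variety of dimension $r$ and bounded complexity has $q^r+O(q^{r-1/2})$ rational points. This has two familiar consequences (see \cite{Ax}).
\begin{itemize}
\item If a morphism on an absolutely irreducible variety has image of dimension $r$, the number of its values at rational points is of order $q^r$.
\item The $K$-points of an absolutely irreducible variety over $K$ are dense. Hence a finite system of equations and inequations over $K$ which is solvable in a regular extension is solvable in $K$.
\end{itemize}
By the second statement and \L o\'s's theorem, if $G(V,K')$ has a cycle of length $l$ for some regular extension $K'/K$, then so do almost all of our finite graphs.

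A \emph{bracket} in two vector fields $X,Y$ means an iterated Lie bracket, including $X$ and $Y$ themselves.

\begin{lemma}\label{fields}
There is a smooth absolutely irreducible locally closed $F\subseteq V$ of dimension $n$, defined over $K$, with the following properties.
\begin{enumerate}
\item On $F$ we have $u\neq v$, and the maps $u$ and $v$ have constant rank $k$.
\item There are vector fields $X,Y$ on $F$, a coordinate $x$ of $v$ and a coordinate $y$ of $u$, with $Xu=0$, $Xx=1$, $Yv=0$ and $Yy=1$.
\item The brackets in $X,Y$ span the tangent space at every $K$-point of $F$.
\end{enumerate}
\end{lemma}

Proof:
The components of the Zariski closure of $V(K)$ are absolutely irreducible. By (\ref{hyp}), one of them is not contained in $u=v$ and has an image under $(u,v)$ of dimension $r\geq k+1$. Cut it by a general affine subspace through a general $K$-point, and use Lemma \ref{smooth}. We get a smooth absolutely irreducible $F$ of dimension $r$, on which $u\neq v$ and $(u,v)$ has injective differential.

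The rational points of $F$ give a subgraph with a number of edges of order $q^r$. So $r=n$, by the Bondy--Simonovits bound. The images of $u$ and $v$ have dimension at most $k$, by (\ref{hyp}). Suppose that $u$ took only $O(q^{k-1})$ values. Keeping the $q^{k-1}$ most frequent values of $v$, we would get a subgraph with $O(q^{k-1})$ vertices and at least a constant times $q^k$ edges, against the same bound. So both images have dimension $k$. After shrinking $F$, the maps $u$ and $v$ are smooth onto smooth varieties, and (1) and (2) hold.

Let $o\in F(K)$. The sequences $o=c_0,c_1,\ldots,c_j$ in $F$, in which consecutive terms have alternately the same $u$ and the same $v$, form a smooth variety of dimension $j$. Let $\Gamma_j$ be its component through the constant sequence, and let $F_j$ be the closure of the image of $c_j:\Gamma_j\to F$. By Lemma \ref{smooth}, the $F_j$ are absolutely irreducible and defined over $K$. They increase with $j$, so they are eventually equal to some $F_\infty$, of dimension $r'$ say. Both $u$ and $v$ have generic fibres of positive dimension on $F_\infty$. So $F_\infty$ gives a subgraph with $O(q^{r'-1})$ vertices and a number of edges of order $q^{r'}$. The Bondy--Simonovits bound forces $r'=n$.

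Thus $c_j$ has generic rank $n$ for large $j$. Near the constant sequence it is given formally by
\begin{equation}\label{flow}
f(c_j)=(g_jf)(o),\qquad g_j=\exp(s_1X_1)\cdots\exp(s_jX_j),
\end{equation}
where the $X_i$ are alternately $X$ and $Y$. We have $\partial g_j/\partial s_i=(g_{i-1}X_ig_{i-1}^{-1})g_j$, and the first factor is a power series whose coefficients are combinations of brackets. So the rank is at most the dimension of the span of the brackets at $o$. This proves (3).
\x

The next lemma is the nilpotent approximation of Rothschild and Stein \cite{RS} (see also \cite{Bel}), with weights chosen so as to give a grading by $\mathbb{Z}^2$.

Choose $r$ such that the brackets of length at most $r$ span the tangent bundle on a dense open set. Give $X$ the weight $\alpha=r+1$ and $Y$ the weight $\beta=r+2$. Let $T^\nu$ be the sheaf spanned by the brackets of weight at most $\nu$. Choose $o\in F(K)$ in this open set, near which all the $T^\nu$ are subbundles.

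Let $K'$ be an extension of $K$. To a word with parameters in $K'[[t]]$ we attach an operator $g$, by the substitution
\[
a(s)\mapsto\exp(t^\alpha sX),\qquad b(s)\mapsto\exp(t^\beta sY).
\]
As in (\ref{flow}), its initial segments define points $o=c_0,c_1,\ldots,c_l$ of $F(K'[[t]])$, and hence edges of $G(V,K'((t)))$. A letter $a(s)$ preserves $u$ and adds $t^\alpha s$ to $x$. A letter $b(s)$ preserves $v$ and adds $t^\beta s$ to $y$. We say that the word \emph{closes} if $c_l=o$.

\begin{lemma}\label{approx}
There is a Lie algebra $\n$ of dimension $n$ over $K$, as in Section 2, with the following properties. A word which closes reduces modulo $t$ to a word which is trivial in $N$. Every smooth relation over $K'$ is the reduction of a word which closes.
\end{lemma}

Proof:
Since $[T^\mu,T^\nu]\subseteq T^{\mu+\nu}$, the space $\n=\bigoplus_\nu T_o^\nu/T_o^{\nu-1}$ is a Lie algebra of dimension $n$, generated by the classes of $X$ and $Y$. Its parts of weight greater than $r\beta$ vanish. A bracket of weight at most $r\beta$ has length at most $r$, because $r\beta<(r+1)\alpha$, and then its weight determines its degrees in $X$ and $Y$. So $\n$ is graded by $\mathbb{Z}^2$.

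Choose brackets $E_1,\ldots,E_n$, of weights $\nu_1,\ldots,\nu_n$, whose classes form a basis of $\n$. By the Campbell--Hausdorff formula, the operator of a word with parameters $s$ is $\exp D$, where $D=\sum_\nu t^\nu D_\nu(s)$. Here $D_\nu(s)$ is a combination of brackets of weight $\nu$, with coefficients polynomial in $s$. Therefore
\[
D(o)=\sum_{i=1}^n t^{\nu_i}\Phi_i(s,t)E_i(o),\qquad \Phi_i\in K[s][[t]],
\]
and $\Phi(s,0)$ is the logarithm of the value of the word in $N$.

The operators $D$ and $\exp D-1$ are right multiples of each other. So the word closes if and only if $D(o)=0$, that is, $\Phi(s,t)=0$. The first assertion follows on putting $t=0$, and the second follows from Hensel's lemma.
\x

We now answer the question of the introduction.

\begin{theorem}\label{girth}
Let $k=4$ or $k\geq6$. For every $M$ there is a constant $C$ with the following property. If $\F_q$ has characteristic greater than $C$, then every algebraic graph over $\F_q$ of complexity at most $M$, with at most $Mq^k$ vertices and more than $Cq^k$ edges, has a cycle of length at most $2k$.
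\end{theorem}

Proof:
Otherwise there is a sequence of graphs satisfying (\ref{hyp}), with no cycle of length at most $2k$. By Theorem \ref{relation}, the algebra $\n$ of Lemma \ref{approx} has a smooth relation of length $2n-2=2k$ over a regular extension $K'$. Lift it to a word which closes.

This word is nontrivial in the free product, since its reduction modulo $t$ is. Put it in reduced form, which does not change its operator. It then has $l\leq2k$ letters, all nonzero, and $l\geq2$ because one nonzero letter changes $x$ or $y$. Consecutive edges among $c_0,\ldots,c_l=c_0$ are distinct, and they share their $u$-end and their $v$-end alternately. So they form a walk without backtracking which contains a cycle of length at most $l$. Since $K'((t))$ is regular over $K$, almost all of the finite graphs have such a cycle, a contradiction.
\x

\begin{theorem}\label{eight}
For $k=4$, the cycle in Theorem \ref{girth} can be taken to have length exactly $8$.
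\end{theorem}

Proof:
Again we start from a sequence satisfying (\ref{hyp}). Here $n=5$, so we may assume that $(\ad X)^2Y\neq0$. Then $\n$ has a quotient with basis $X,Y_0,Y_1,Y_2$, in which the $Y_j$ commute.

We first check that $N$ has no relation of length at most $7$. Such a relation could be taken cyclically reduced. Lengths $1$ and $2$ are impossible, so it would have $2l$ letters with $l=2$ or $3$. In the quotient it would give $\sum_{i=1}^l y_i\exp(x_i\ad X)Y=0$, with all $y_i\neq0$ and with cyclically consecutive $x_i$ distinct. Then all the $x_i$ are distinct, and the Vandermonde determinant gives a contradiction.

Hence all eight parameters of the smooth relation are nonzero. Lift it to a word which closes, and let $v_i$ be the vertex at which the $i$th step is taken, so that $v_i$ lies on $c_{i-1}$ and $c_i$. We must show that $v_1,\ldots,v_8$ are distinct. If $j-i$ is odd then $v_i\neq v_j$, since $u(o)\neq v(o)$.

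Suppose that $v_i=v_j$ with $j-i\in\{2,4,6\}$, say $u(c_i)=u(c_{j-1})$. Then $x(c_i)-x(c_{j-1})=t^\alpha\sigma$ for some $\sigma\in K'[[t]]$. The map $(u,x)$ has injective differential at $o$, so the letter $a(\sigma)$ leads from $c_{j-1}$ to $c_i$. Thus the letters $i+1,\ldots,j-1$, followed by $a(\sigma)$, form a word which has a conjugate that closes. By Lemma \ref{approx}, its reduction is a relation of length at most $6$, which is impossible. So we have an $8$-cycle over $K'((t))$, and therefore in almost all of the finite graphs. This contradicts (\ref{hyp}).
\x

\noindent
{\bf Example:} Join $(p_1,\ldots,p_4)$ to $[l_1,\ldots,l_4]$, in two copies of $\F_q^4$, when
\[
p_i+l_i=f_i(p_1,l_1,\ldots,p_{i-1},l_{i-1})\qquad(i=2,3,4).
\]
These are the graphs of \cite{LaW}. If the characteristic is large in terms of the degrees of the $f_i$, the graph has an $8$-cycle. So does any subgraph of bounded complexity which keeps a fixed positive proportion of the edges.

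\medskip

\noindent
{\bf Remark}: There is no congruence condition on $q$ in these theorems. They also exclude constructions which would rely on some polynomial having no root in $\F_q$.

\section{Arbitrary Degree}

One might try graphs with $q^{ke}$ vertices and degree $q^e$, for some $e\geq2$. This cannot succeed for all large primes at once.

\begin{theorem}
Let $k\geq2$, let $V$ be defined over $\mathbb{Z}$, and suppose that the number $m_p$ of vertices of $G(V,\F_p)$ tends to infinity. Suppose that, for some $c>0$ and all large primes $p$, this graph has at least $c\,m_p^{1+1/k}$ edges and no cycle of length at most $2k$. Then $k\in\{2,3,5\}$.
\end{theorem}

Proof:
Let $d$ and $r$ be the dimensions of the constructible sets of vertices and of edges of $G=G(V,\overline{\mathbb{Q}})$. Infinitely many primes split completely in a number field over which all the components of $V$ are defined. For these primes, the numbers of vertices and edges have orders $p^d$ and $p^r$, by Lang--Weil. So $d\geq1$ and $r\geq d+d/k$. A cycle of $G$ is defined over a number field, and reduces to a cycle for infinitely many $p$. So $G$ has no cycle of length at most $2k$.

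Choose a smooth irreducible variety $F$ of dimension $r$, consisting of adjacent pairs $(u,v)$, such that $u$ and $v$ are smooth maps onto smooth varieties $P$ and $L$. Their fibres have dimensions $e_1,e_2\geq d/k$. Let $W$ be the variety of walks $v_0,\ldots,v_k$ with $v_0\in P$, which alternate between $P$ and $L$ along edges of $F$. It is smooth, of pure dimension
\[
\dim P+e_1+e_2+e_1+\cdots\qquad(k\textrm{ terms after }\dim P).
\]
The walks without backtracking form a dense open set $W^\circ$. On $W^\circ$ the map $\pi=(v_0,v_k)$ is injective, because $G$ has no short cycle. Hence $\dim W\leq\dim P+d$. It follows that $e_1=e_2=d/k$, that $\dim P=\dim L=d$, and that $r=d+d/k$.

Now $\pi$ is a map between smooth varieties of the same dimension. In characteristic $0$, injectivity implies that its Jacobian determinant has no zero on $W^\circ$. The complement of $W^\circ$ has codimension $d/k$. If $d/k\geq2$, the determinant therefore has no zero on $W$, and all the fibres of $\pi$ are finite. But in a walk beginning $v_0,v_1,v_0$ we can move $v_1$ without moving the ends. So $d=k$ and $r=k+1$. Theorem \ref{girth}, applied at the split primes, now excludes $k=4$ and $k\geq6$.
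\x

\noindent
{\bf Remark}: In large characteristic, our results leave open only the case of degree $q^e$ with $e\geq2$, for equations which are not required to work modulo all large primes.

\begin{thebibliography}{99}

\bibitem{AMR} Y. Aubry, G. McGuire, F. Rodier, A few more functions that are not APN infinitely often, Contemp. Math. 518 (2010).

\bibitem{Ax} J. Ax, The elementary theory of finite fields, Ann. of Math. 88 (1968).

\bibitem{Bel} A. Bella\"iche, The tangent space in sub-Riemannian geometry, in \emph{Sub-Riemannian Geometry}, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{Be} C. T. Benson, Minimal regular graphs of girths eight and twelve, Canad. J. Math. 18 (1966).

\bibitem{BBK} P. Blagojevi\'c, B. Bukh, R. Karasev, Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions, Israel J. Math. 197 (2013).

\bibitem{BS} J. A. Bondy, M. Simonovits, Cycles of even length in graphs, J. Combin. Theory Ser. B 16 (1974).

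\bibitem{BJ} B. Bukh, Z. Jiang, Bipartite algebraic graphs without quadrilaterals, Discrete Math. 341 (2018).

\bibitem{Co} D. Conlon, Graphs with few paths of prescribed length between any two vertices, Bull. London Math. Soc. 51 (2019).

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971).

\bibitem{DZ} N. Day, I. Zelenko, Canonical frames for bracket generating rank 2 distributions which are not Goursat, preprint, 2025.

\bibitem{Er} P. Erd\H{o}s, Extremal problems in graph theory, in \emph{Theory of Graphs and its Applications} (Smolenice, 1963), Prague, 1964.

\bibitem{FH} W. Feit, G. Higman, The nonexistence of certain generalized polygons, J. Algebra 1 (1964).

\bibitem{LW} S. Lang, A. Weil, Number of points of varieties in finite fields, Amer. J. Math. 76 (1954).

\bibitem{LSW} F. Lazebnik, S. Sun, Y. Wang, Some families of graphs, hypergraphs and digraphs defined by systems of equations: a survey, Lecture Notes Semin. Interdiscip. Mat. 14 (2017).

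\bibitem{LUW} F. Lazebnik, V. A. Ustimenko, A. J. Woldar, A new series of dense graphs of high girth, Bull. Amer. Math. Soc. 32 (1995).

\bibitem{LaW} F. Lazebnik, A. J. Woldar, General properties of some families of graphs defined by systems of equations, J. Graph Theory 38 (2001).

\bibitem{RS} L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, Acta Math. 137 (1976).

\bibitem{TW} T. A. Terlep, J. Williford, Graphs from generalized Kac--Moody algebras, SIAM J. Discrete Math. 26 (2012).

\bibitem{Ve} J. Verstra\"ete, Extremal problems for cycles in graphs, in \emph{Recent Trends in Combinatorics}, Springer, 2016.

\bibitem{VW} J. Verstra\"ete, J. Williford, Graphs without theta subgraphs, J. Combin. Theory Ser. B 134 (2019).

\bibitem{We} R. Wenger, Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s, J. Combin. Theory Ser. B 52 (1991).

\end{thebibliography}

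\end{document}
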